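\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BW}{\mathbb W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ol}{\overline}
\newcommand{\bs}{\backslash}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

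\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Non-tempered descents of Siegel cusp forms]
{On non-tempered descents of Siegel cusp forms and the
Resnikoff--Salda\~na conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a non-zero Siegel cusp form of degree $n$ and weight $k\ge 2n$
on a congruence subgroup. Resnikoff and Salda\~na conjectured that its
Fourier coefficients are $O((\det T)^{k/2-(n+1)/4+\varepsilon})$. We show
that if $n\ge10$ is even, or $n\ge29$, then every such $F$ is a
counterexample, and that the conjectured exponent is too small by at least
$n/42-2$. If $n$ is even and $F$ is an eigenform satisfying the Ramanujan
conjecture, it is too small by at least $n/16-1$. We obtain these bounds by
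proving that the Fourier--Jacobi descents of a form which is not too far
from tempered always have a strongly non-tempered constituent.
\end{abstract}

\maketitle

\section{Introduction}

Let $F\neq0$ be a Siegel cusp form of degree $n$ and integral weight $k$ on
a congruence subgroup of $Sp_{2n}(\BZ)$, with Fourier expansion
$F(Z)=\sum_{T>0}a(T)e^{2\pi i\,\tr(TZ)}$. Hecke's argument gives
$a(T)\ll(\det T)^{k/2}$, and a small power saving is known for large
weights (\cite{BK93}). The Rankin--Selberg method (\cite{BR88}) shows that
the mean size of $a(T)$ is $(\det T)^{k/2-(n+1)/4}$. The following
conjecture says that no coefficient is much larger than the mean. For $n=1$
it is Deligne's theorem.

\begin{conj}[Resnikoff--Salda\~na, \cite{RS74}]\label{conj}
For every $\varepsilon>0$,
$$a(T)\ll_{F,\varepsilon}(\det T)^{\frac k2-\frac{n+1}4+\varepsilon}.$$
\end{conj}

The conjecture is known to fail for certain lifts from smaller groups, such
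as Saito--Kurokawa and Ikeda lifts (\cite{BR88}, \cite{K04}). These forms
also violate the Ramanujan conjecture, and the bound has been expected to
hold once the lifts are excluded. See \cite{DK13} for a discussion, and
\cite{JLS23}, \cite{PS23} for degree two.

Let $\delta(F)$ be the infimum of the numbers $\delta$ such that the Fourier
coefficients of $F|_k\gamma$ are $O((\det T)^{k/2-(n+1)/4+\delta})$ for all
$\gamma\in Sp_{2n}(\BZ)$. Conjecture \ref{conj} predicts $\delta(F)=0$, and
Hecke's bound is $\delta(F)\le(n+1)/4$. Our first theorem shows that
excluding the lifts does not help, and that $\delta(F)$ has order of
magnitude $n$ for every form.

\begin{thm}\label{main1}
Assume that $n\ge10$ is even, or that $n\ge29$. For every non-zero cusp form
$F$ of degree $n$ and weight $k\ge2n$,
$$\delta(F)\ge\max\Big(\frac1{60},\ \frac n{42}-2\Big).$$
\end{thm}

The bound is better for the forms which were expected to satisfy the
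conjecture.

\begin{thm}\label{main2}
Assume that $n\ge10$ is even and $k\ge 2n$. If $F$ is a Hecke eigenform with
Satake parameters of absolute value one at almost all primes, then
$$\delta(F)\ge\max\Big(\frac1{12},\ \frac n{16}-1\Big).$$
\end{thm}

Both theorems come from a result on automorphic descents, for which we need
some notation. Let $\BA$ be the ring of adeles of $\BQ$, let $\psi$ be the
standard character of $\BQ\bs\BA$, and write $[H]=H(\BQ)\bs H(\BA)$. Put
$G_d=Sp_{2d}$. Representations of $G_d$ are allowed to be genuine
representations of the double cover. For a symplectic space $W$ we identify
$\mathfrak{sp}(W)$ with $\Sym^2W$, and for subspaces $A,B$ we write $AB$ for
the span of the products. A unipotent group and its Lie algebra are denoted
by the same symbol. Thus the stabilizer of an isotropic subspace $X$ has
unipotent radical $U_X=XX^\perp$, with centre $X^2$.

A quadratic form $q$ on $X$ defines a character $\psi_q$ of $[X^2]$, and
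$\xi_q$ denotes the corresponding Fourier coefficient of an automorphic
function $\xi$. If $q$ is non-degenerate, let $\omega_q$ be the Weil
representation of the Jacobi group $Sp(X^\perp/X)\ltimes U_X$, let
$\theta_q^\phi$ be its theta series, and put
$$\FJ_q^\phi(\xi)(h)=\int_{[U_X]}\xi(uh)\ol{\theta_q^\phi(uh)}\,du.$$
The descent $\cD_q\Pi$ of an invariant space $\Pi$ of automorphic functions
is the space of these coefficients. Such spaces consist of smooth functions
of uniform moderate growth and are taken up to closure. The descent depends
only on the isometry class of $q$, and $\cD_{q\perp q'}=\cD_{q'}\cD_q$.
By the Stone--von Neumann theorem (see \cite[Section 1]{I94}),
\begin{equation}\label{svn}
\{\xi_q:\xi\in\Pi\}=\mathrm{span}\{\theta_q^\phi\cdot\xi':\xi'\in\cD_q\Pi\}
\end{equation}
as spaces of functions on the Jacobi group.

We call a cuspidal representation \emph{holomorphic of weight $\ell$} if it
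is generated by holomorphic cusp forms of scalar weight
$\ell\in\frac12\BZ$. The \emph{exponents} of an unramified representation of
$G_d(\BQ_p)$ are the numbers $\nu_1,\dots,\nu_d\ge0$ such that its Satake
parameters have absolute values $p^{\pm\nu_i}$.

\begin{thm}\label{main3}
Let $n$ and $m\ge4$ be even, and let $\pi$ be an irreducible cuspidal
representation of $G_n(\BA)$, holomorphic of integral weight $k\ge2n$. Assume
that there is $\nu<\frac{n-1}2-m$ which bounds the exponents of $\pi_p$ for
almost all $p$. Then there are integers $b\ge m-2$ and $d\le b+4$, a positive
definite form $T_0$ of dimension $n-d$, and an irreducible summand $\sigma$
of $\cD_{T_0}\pi$ with the following property. For almost all $p$, the $d$
Satake parameters of $\sigma_p$ can be chosen so that $b$ of them form a
geometric progression of ratio $p$.
\end{thm}

The proof uses residual representations. Let $\tau$ be a cuspidal
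representation of $PGL_2(\BA)$, and let $\Delta_a$ be the associated Speh
representation of $GL_{2a}(\BA)$. We write $\times$ and $\rtimes$ for
normalized induction and put $I_a(s)=\Delta_a|\cdot|^s\rtimes1$, a
representation of $G_{2a}(\BA)$. We need the following known facts.
\begin{enumerate}
\item[(E1)] The Eisenstein series attached to $I_a(s)$ has at most simple
poles for $s>0$, and its residues there are square-integrable
(\cite{JLZ13}, \cite{GS22}).
\item[(E2)] Assume $L(\frac12,\tau)\ne0$. The residues at $s=\frac a2$ form
an irreducible representation $\cE_a$, and $\cE_{a,v}$ is the Langlands
quotient of
$\tau_v|\cdot|^{a-\frac12}\times\dots\times\tau_v|\cdot|^{\frac12}\rtimes1$.
The intertwining operator $M_a(s):I_a(s)\to I_a(-s)$ has a simple pole at
$\frac a2$, and the image of its residue is isomorphic to $\cE_a$
(\cite[Section 3 and Theorem 7.1]{Liu13}).
\item[(E3)] Under the same assumption, $\cD_H\cE_{a+1}=\cE_a$, where
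$H=\langle1,-1\rangle$ is the hyperbolic plane (\cite[(7.8)]{Liu13}).
\end{enumerate}

We use the descents of $\cE_a$ as kernels for lifting from $G_d$ to $G_{2t}$.
These are non-holomorphic versions of Ikeda's Miyawaki liftings
(\cite{I06}); see \cite{GRS05} for kernels of this kind. We first show that
some descent of $\pi$ has a non-zero lift with $d-t\ge m$. The argument is
an analogue of the second term identity in the Siegel--Weil formula
(\cite{KR94}, \cite{GQT14}, and \cite{GS24a} for Speh representations),
applied to an integral of Ginzburg--Soudry and Jin--Yan (\cite{GS20},
\cite{JY23}). We then lower $t$ without lowering $d-t$. This can be done as
long as the lift has an isotropic Fourier coefficient, and for $t\ge3$ such
a coefficient is forced by Meyer's theorem and an obstruction at the real
place.

\begin{rmk}
We prove nothing for $n\le 9$, for odd $n\le27$, or for $k<2n$. The large
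coefficients which we find are attached to matrices that are highly
divisible at one prime. So the restriction of Conjecture \ref{conj} to
fundamental discriminants is not affected.
\end{rmk}

Section 2 deduces Theorems \ref{main1} and \ref{main2} from Theorem
\ref{main3}. Section 3 reduces Theorem \ref{main3} to Lemma \ref{real} and
Proposition \ref{start}, which are proved in Sections 4 and 5. The latter
rests on a local statement, Lemma \ref{local}, which is proved in Section 6.

\section{Proof of Theorems \ref{main1} and \ref{main2}}

For a holomorphic cuspidal representation $\pi$, let $\delta(\pi)$ be the
supremum of $\delta(F)$ over the holomorphic forms $F$ in $\pi$. The
definition also makes sense in half-integral weight. Every element of
$G_n(\BQ)$ is the product of an element of $G_n(\BZ)$ and an element of the
Siegel parabolic subgroup. Hence all finite adelic translates $F'$ of $F$
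satisfy $\delta(F')\le\delta(F)$. In particular $\delta(\pi)\le\delta(F)$
for every irreducible summand $\pi$ of the representation generated by $F$.

Part (2) of the next lemma is a quantitative form of the familiar fact that
Conjecture \ref{conj} implies the Ramanujan conjecture.

\begin{lem}\label{exponents}
(1) Let $\pi$ be holomorphic of degree $n$ and weight $k$, and let $T_0$ be
positive definite of dimension $e<n$. Then $\cD_{T_0}\pi$ is cuspidal and
holomorphic of weight $k-\frac e2$, and $\delta(\cD_{T_0}\pi)\le\delta(\pi)$.

(2) Let $\sigma$ be irreducible and holomorphic of degree $d$, and unramified
at an odd prime $p$. The exponents of $\sigma_p$ satisfy
$\sum_i\nu_i\le2d\,\delta(\sigma)$.
\end{lem}

\begin{proof}
(1) The Lie algebra of the Jacobi group and $\mathfrak k+\mathfrak p^-$
together span the complexified Lie algebra of $G_n$. So $\cD_{T_0}\pi$ is
generated by the coefficients of the holomorphic vectors, and for these only
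the Gaussian component of $\phi_\infty$ contributes. We obtain linear
combinations of theta components of classical Fourier--Jacobi coefficients.
These are cusp forms of weight $k-\frac e2$. The coefficient of a theta
component at $B$ is a coefficient $a(T)$ of a form in $\pi$, where
$\det T/\det B$ is constant. Finally, $\frac k2-\frac{n+1}4$ does not change
when $(n,k)$ is replaced by $(n-e,k-\frac e2)$.

(2) Let $N$ be the Siegel unipotent radical, and let
$z=\diag(p1_d,p^{-1}1_d)\in G_d(\BQ_p)$. Since $\sigma_p$ embeds in the
principal series with exponents $-\nu_i$, the element $z$ has an eigenvalue
$\lambda$ on the unnormalized Jacquet module $(\sigma_p)_N$ with
$|\lambda|=p^{\sum\nu_i-d(d+1)/2}$. By Jacquet's lemma there are a compact
open subgroup $N_0\subset N(\BQ_p)$, given volume one, and a holomorphic form
$\varphi\neq0$ in $\sigma$ such that
$\int_{N_0}\sigma(uz)\varphi\,du=\lambda\varphi$. Choose $T$ with
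$\varphi_T(1)\ne0$. Then $\varphi_T(z^j)=\lambda^j\varphi_T(1)$ for $j\ge0$.

Let $\ell$ be the weight. Up to a bounded factor, $\varphi_T(z^j)$ is
$p^{-jd\ell}$ times the coefficient at $p^{2j}T$ of one of finitely many
translates of $\varphi$. Therefore
$|\lambda|^j\ll p^{-jd(d+1)/2+2jd\delta}$ for every $\delta>\delta(\sigma)$.
\end{proof}

Let $\pi$ and $m$ satisfy the hypotheses of Theorem \ref{main3}. A
progression of length $b$ contributes at least $\lfloor b^2/4\rfloor$ to the
sum of the exponents of $\sigma_p$, and $\lfloor b^2/4\rfloor/(2b+8)$
increases with $b$. Lemma \ref{exponents} therefore gives
\begin{equation}\label{basic}
\delta(\pi)\ge\frac{(m-2)^2}{8(m+2)}>\frac{m-6}8 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}]
Apply \eqref{basic} with $\nu=0$ and with $m$ the largest even integer less
than $n/2$. Then $m\ge\max(4,\frac n2-2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
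First let $n\ge10$ be even. Let $\pi$ be an irreducible summand of the
representation generated by $F$, and put $\delta=\delta(\pi)$. Lemma
\ref{exponents} shows that $\delta\ge0$.

By the classification of the unramified unitary dual (\cite{MT11}), the
numbers $\pm\nu_i$ attached to $\pi_p$, together with $0$, form a union of
arithmetic progressions of step one whose centres lie in $(-1,1)$. If $\nu_1$
is the largest exponent, then all positive terms of $\nu_1,\nu_1-1,\dots$ are
exponents, and so $\sum\nu_i\ge\nu_1(\nu_1+1)/2$. By Lemma \ref{exponents},
we may take in Theorem \ref{main3} the number $\nu\ge0$ defined by
$$\nu(\nu+1)=4n\delta .$$

If $\delta<\frac3{160}$, then $\nu<\frac{n-9}2$, and \eqref{basic} with $m=4$
gives $\delta\ge\frac1{12}$, a contradiction. If $n\ge28$ and
$\delta<\frac3{10}$, then $\nu<\frac{n-17}2$, and $m=8$ gives
$\delta\ge\frac9{20}$, again a contradiction. Next let $m$ be the largest even
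integer less than $\frac{n-1}2-2\sqrt{n\delta}$. We have $8\delta\ge m-6$, by
\eqref{basic} if $m\ge4$ and trivially otherwise. Hence
$$8\delta+2\sqrt{n\delta}\ge\frac{n-17}2 .$$
Since $\frac8{42}+\frac2{\sqrt{42}}<\frac12$, this forces
$\delta\ge\frac n{42}-\frac32$. Thus, for even $n$,
\begin{equation}\label{even}
\delta(F)\ge\max\Big(\frac3{160},\frac n{42}-\frac32\Big),\qquad
\delta(F)\ge\frac3{10}\ \text{ if } n\ge28 .
\end{equation}

Now let $n\ge29$ be odd. As $G_n(\BQ)$ is dense in $G_n(\BR)$, some rational
translate of $F$ has non-zero restriction to
$\mathfrak H_{n-1}\times\mathfrak H_1$. Let $F_1$ be a non-zero Fourier
coefficient of this restriction in the last variable, of index $l$ say. It is
a cusp form of degree $n-1$ and weight $k$. At any cusp, its coefficient at
$B$ is a sum of coefficients of a translate of $F$ at the matrices
$\left(\begin{smallmatrix}B&R\\{}^tR&l\end{smallmatrix}\right)$. Here $R$ runs
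over the points of a fixed lattice with ${}^tRB^{-1}R<l$. The minimum of $B$
is bounded below, so there are $O((\det B)^{1/2})$ such points, and each
matrix has determinant at most $l\det B$. It follows that
$\delta(F_1)\le\delta(F)+\frac14$. Applying \eqref{even} to $F_1$ gives
$\delta(F)\ge\max(\frac1{20},\frac n{42}-2)$.
\end{proof}

\section{Proof of Theorem \ref{main3}}

From now on $n,m,k,\pi$ are as in Theorem \ref{main3}. Put
$$\kappa=k-\frac n2,\qquad r=n-m .$$
Then $r>m$ and $\kappa>n+m$. The representation $\tau$ will have
$L(\frac12,\tau)\ne0$, and $\tau_\infty$ will be the discrete series of
weight $2\kappa$.

Over a local field, let $\cP_N(\mu)$ be the representation of $G_N$ induced
from the character $\mu\circ\det$ of the Siegel parabolic subgroup, twisted by
the Weil factor in the genuine case. For a smooth representation $\Pi$, let
$\FJ_q(\Pi)$ be the space of $U_X$-coinvariants of $\Pi\otimes\ol{\omega_q}$.
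Over $\BR$ we use completed tensor products and Hausdorff coinvariants. For
a vector $e\neq0$ and $w\in e^\perp/e$, let $\psi_w$ be the character
$ev\mapsto\psi(\langle w,v\rangle)$ of $U_e$. We regard $U_w$ as a subgroup
of $Sp(e^\perp/e)$.

\begin{lem}\label{degenerate}
(1) Let $q$ be non-degenerate of dimension $l\le N$. Then
$\FJ_q(\cP_N(\mu))$ is a quotient of some $\cP_{N-l}(\mu')$, and $SO(q)$ acts
trivially on it. If $l$ is even, then $\mu'=\mu\chi_q$, where $\chi_q$ is the
discriminant character.

(2) Over $\BQ_p$, if $w\ne0$, then $U_w$ acts trivially on the
$(U_e,\psi_w)$-coinvariants of $\cP_N(\mu)$.
\end{lem}

\begin{proof}
Both parts are standard applications of Bruhat theory on the variety of
Lagrangians $L$.

(1) If $X_0=L\cap X\neq0$, then $X_0X$ fixes $L$ and acts unipotently on the
jets at $L$, while $\psi_q$ is non-trivial on it. So these $L$ do not
contribute. The remaining $L$ form one orbit of the Jacobi group. The
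coinvariants of $\omega_q$ under the stabilizer of $L$ in $U_X$ are given by
evaluation at $0$ in the Schr\"odinger model. The formulas for this model give
$\cP_{N-l}(\mu')$ and the action of $SO(q)$.

(2) The character $\psi_w$ is trivial on the stabilizer of $L$ in $U_e$ only
if $e\notin L$ and the image of $L\cap e^\perp$ in $e^\perp/e$ contains $w$.
The group $U_w$ fixes every Lagrangian of $e^\perp/e$ which contains $w$, and
acts on it with determinant one.
\end{proof}

If $\tau_p=\chi\times\chi^{-1}$ is unramified, then comparing Satake
parameters shows that $\cE_{a,p}$ is a subquotient of $\cP_{2a}(\chi)$. The
functor $\FJ_q$ is exact over $\BQ_p$. Hence $\FJ_q(\cE_{a,p})$ is also a
subquotient of some $\cP_N(\mu)$.

\begin{lem}\label{small}
Let $\xi\in\cD_q\cE_a$, and let $\xi_w$ be its $(U_e,\psi_w)$-coefficient.
Then $\xi_0=0$, and for $w\ne0$ the function $\xi_w$ is left invariant under
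$U_w(\BA)$.
\end{lem}

\begin{proof}
Let $w\ne0$. By Lemma \ref{degenerate}(2), $\xi_w$ is left invariant under
$U_w(\BQ_p)$ for an unramified $p$. It is also left invariant under
$U_w(\BQ)$, and $U_w(\BQ)U_w(\BQ_p)$ is dense in $U_w(\BA)$.

For $\xi\in\cE_a$ we have $\xi_0=0$, because the cuspidal support lies on
$GL_2^a$. In general write $\xi=\FJ_q^\phi(\zeta)$ with $\zeta\in\cE_a$, where
$q$ is a form on $X$. Unfold the theta series in the mixed model attached to
$e$. This expresses $\xi_0$ through translates of the coefficient of $\zeta$
along $X^2$ and $e(X\oplus e)^\perp$, with character $\psi_q$ on the first
group and the trivial character on the second. That coefficient is the
$\psi_q$-coefficient of $\sum_{w\in X(\BQ)}\zeta_w$. The term $w=0$ vanishes.
For $w\ne0$, the function $\zeta_w$ is invariant under $wX\subset U_w$, on
which $\psi_q$ is non-trivial, so this term contributes nothing either.
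\end{proof}

Let $T_0$ be positive definite of dimension $n-d$, let $a<\kappa$, and let $q$
be a rational quadratic form of signature $(a-d-t,\,a-t)$. Then $\cD_q\cE_a$
lives on $G_{d+2t}\supset G_d\times G_{2t}$. For $\xi\in\cD_q\cE_a$ and
$\varphi\in\cD_{T_0}\pi$, define the lift
\begin{equation}\label{lift}
\cM(h)=\int_{[G_d]}\xi(g,h)\ol{\varphi(g)}\,dg,\qquad h\in G_{2t}(\BA).
\end{equation}
The integrand is not genuine in $g$, since $\dim q\equiv\dim T_0\pmod 2$. We
call the pair $(d,t)$ \emph{effective} if \eqref{lift} is non-zero for some
choice of $T_0,a,q,\xi,\varphi$.

The next two statements are proved in Sections 5 and 4, respectively.

\begin{prop}\label{start}
For a suitable $\tau$, there is an effective pair $(d,t)$ with $d-t\ge m$.
\end{prop}

\begin{lem}\label{real}
Let $t\ge2$, and let $a,q,d$ be as above. Let $\sigma_\infty$ be the lowest
weight representation of $G_d(\BR)$ of scalar weight $\kappa+\frac d2$, and
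let $\Pi_\infty$ be an irreducible unitary lowest or highest weight
representation of $G_{2t}(\BR)$. Then there is no non-zero continuous
$G_d\times G_{2t}$-invariant functional on
$\FJ_q(\cE_{a,\infty})\hot\ol{\sigma_\infty}\hot\ol{\Pi_\infty}$.
\end{lem}

\begin{prop}\label{step}
If $(d,t)$ is effective and $d>t\ge3$, then $(d,t-1)$ or $(d-1,t-1)$ is
effective.
\end{prop}

\begin{proof}
Let $W_d$ and $W_{2t}$ be the symplectic spaces of $G_d$ and $G_{2t}$. Fix
$e\ne0$ in $W_{2t}$, and put $\cI=\cD_q\cE_a$.

The constant term of a lift $\cM$ along $U_e\cap G_{2t}$ is
$$\int_{[G_d]}\sum_{w\in W_d(\BQ)}\xi_w(g,h)\ol{\varphi(g)}\,dg .$$
By Lemma \ref{small}, the term $w=0$ vanishes. The other $w$ form one orbit of
$G_d(\BQ)$. After unfolding, the same lemma produces a constant term of
$\varphi$ as an inner integral. So this constant term of $\cM$ is zero.

\smallskip\noindent
\textbf{Case 1: some lift has a non-zero constant term along $e^2$.}
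By what we just proved, it has a non-zero $\psi_w$-coefficient with $w\ne0$.
Choose $e'\in e^\perp\cap W_{2t}$ with $\langle w,e'\rangle=1$. Then $\cM$ has
a non-zero coefficient along $\langle e,e'\rangle^2$, for a binary form which
vanishes on $e^2$ but not on $ee'$. Such a form is isometric to $H$. By
\eqref{svn},
$$\int_{[G_d]}\theta_H(g)\xi'(g,h)\ol{\varphi(g)}\,dg\ne0$$
for some theta series $\theta_H$, some $\xi'\in\cD_H\cI$ and some
$h\in G_{2t-2}(\BA)$. Poisson summation gives
$\theta_H(g)=\sum_{w\in W_d(\BQ)}\Phi(g^{-1}w)$ with a Schwartz function
$\Phi$.

If the term $w=0$ contributes, then $(d,t-1)$ is effective, with the form
$q\perp H$. Otherwise we unfold the sum over $w\neq0$. The integral of some
translate of $\xi'\ol\varphi$ over $[G_{d-1}\ltimes (U_w\cap G_d)]$ is then
non-zero. Expand both factors along the centre $w^2$. Since $\varphi$ lies in
a holomorphic cuspidal representation, only the unary forms $\langle x\rangle$
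with $x>0$ occur. Applying \eqref{svn} to $\xi'$, we get a non-zero lift of
$\cD_{T_0\perp\langle x\rangle}\pi$ with kernel in
$\cD_{H\perp\langle x\rangle}\cI$. The form $q\perp H\perp\langle x\rangle$ has
the signature required for $(d-1,t-1)$, so this pair is effective.

\smallskip\noindent
\textbf{Case 2: all lifts have zero constant term along $e^2$.}
We show that this is impossible. Every proper parabolic subgroup has a
conjugate of $e^2$ in its unipotent radical, so the lifts are cuspidal.
Moreover, their Fourier coefficients $\cM_B$ along the Siegel unipotent
radical $N$ vanish whenever $B$ has a non-zero rational isotropic vector. As
$2t\ge5$, Meyer's theorem shows that only definite $B$ occur.

Choose an irreducible $\sigma\subset\cD_{T_0}\pi$ with non-zero lifts, and an
irreducible summand $\Pi$ of the closure of these lifts in $L^2$. We argue as
in \cite{H81}. A Schwartz function on $N(\BR)$ whose Fourier transform vanishes
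on the definite forms kills every lift, as one sees from the Fourier
expansion. So the $N(\BR)$-spectrum of $\Pi_\infty$ consists of semi-definite
forms.

For a real vector $v\ne0$, let $P_v$ be the projection onto the positive
spectrum of the one-parameter group $v^2$. It commutes with the stabilizer of
the line $\BR v$. By the Howe--Moore theorem, $v^2$ has no fixed vector. Hence
$P_{v_1}=P_{v_2}$ for independent vectors $v_1,v_2$ in the Lagrangian which
defines $N$. The two stabilizers generate $G_{2t}(\BR)$, so $P_{v_1}$ is $0$
or $1$. By conjugation, $P_v=P_{v_1}$ for all $v$. The centre of
$\mathfrak k$ is spanned by a sum of elements $v^2$, so its spectrum is bounded
on one side. Thus $\Pi_\infty$ is a lowest or highest weight representation.
Since $\sigma$ has weight $\kappa+\frac d2$, this contradicts Lemma \ref{real}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Propositions \ref{start} and \ref{step}, there is an effective pair $(d,t)$
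with $t\le2$ and $d-t\ge m$. Put $b=d-2t$, so that $b\ge m-2$ and $d\le b+4$.
Let $\sigma\subset\cD_{T_0}\pi$ be irreducible with a non-zero lift. For almost
all $p$, $\sigma_p$ is a quotient of the restriction of $\FJ_q(\cE_{a,p})$ to
$G_d$. So it is a subquotient of the restriction of some $\cP_{d+2t}(\mu)$.

Filter this restriction by $j=\dim(L\cap W_d)$, where $L$ runs over the
Lagrangians. We always have $j\ge d-2t=b$. The $j$-th graded piece is induced
from a representation of $GL_j\times G_{d-j}$ on which $GL_j$ acts by a
character. Hence $j$ of the Satake parameters of $\sigma_p$ form a progression
of ratio $p$, for some $j\ge b$.
\end{proof}

\section{Proof of Lemma \ref{real}}

In this section the field is $\BR$. For $t<\kappa$ put
$$\cP^\pm_{2t}=\cP_{2t}\big(\mathrm{sgn}^\kappa|\cdot|^{\pm(\kappa-\frac12)}\big).$$
These two representations are Hermitian duals of each other. We recall their
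structure from \cite{KR90}, \cite{Lee96} and \cite{S93}. The $K$-types are the
representations of $U(2t)$ with highest weights $\lambda$ such that all
$\lambda_j\equiv\kappa\pmod2$, and each occurs once. In $\cP^+_{2t}$ the Lie
algebra moves $\lambda$ to each dominant weight $\lambda\pm2e_j$, with two
exceptions:
\begin{itemize}
\item $\lambda_j$ cannot be raised when $\lambda_j=j-1-\kappa-t$;
\item $\lambda_j$ cannot be lowered when $\lambda_j=j+\kappa-t$.
\end{itemize}
The irreducible submodules of $\cP^+_{2t}$ are
$$\cL_{t,i}=\{\lambda_i\ge i+\kappa-t,\ \ \lambda_{i+1}\le i-\kappa-t\},
\qquad 0\le i\le2t,\quad i\equiv t\ (\mathrm{mod}\ 2).$$
They are unitary, and they are also the irreducible quotients of
$\cP^-_{2t}$. The module $\cL_{t,i}$ is realized on the $L^2$-space of the cone
of forms of signature $(i,2t-i)$ (\cite{KV79}, \cite{S93}). So it has a
non-zero continuous $\psi_B$-functional for every $B$ of this signature.

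By Lemma \ref{degenerate}(1), the space of $\psi_B$-functionals on
$\cP^-_{2t}$ has dimension at most one. A non-zero functional cannot factor
through two non-isomorphic irreducible quotients. Therefore
\begin{equation}\label{signature}
\begin{gathered}
\cL_{t,t}\text{ has no }\psi_B\text{-functional}\\
\text{if $B$ has signature }(i,2t-i),\quad i\equiv t\ (\mathrm{mod}\ 2),
\quad i\ne t.
\end{gathered}
\end{equation}

\smallskip\noindent
\textbf{Step 1: $\cE_{a,\infty}\cong\cL_{a,a}$.}
The module $\cL_{a,a}$ has infinitesimal character
$(\kappa+a-1,\dots,\kappa-a)$, which is regular because $a<\kappa$. It contains
the $K$-type $(\kappa,\dots,\kappa,-\kappa,\dots,-\kappa)$. All its other
$K$-types are obtained by adding roots $2e_j$ with $j\le a$ and $-2e_j$ with
$j>a$. By \cite[Theorem 5.3]{VZ84}, these properties characterize a module
$A_{\mathfrak q}(\lambda)$ with Levi subgroup $U(a,a)$. By
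\cite[Theorem 6.16]{VZ84}, this module is the Langlands quotient described in
(E2).

\smallskip\noindent
\textbf{Step 2: if $q'$ has signature $(a-t,a-t)$, then
$\FJ_{q'}(\cE_{a,\infty})$ is $\cL_{t,t}$ or zero.}
By Step 1 and Lemma \ref{degenerate}(1), it is a quotient of $\cP_{2t}^-$. If it
maps onto $\cL_{t,i}$, then $\cL_{a,a}$ has a functional of signature
$(i+a-t,\,a+t-i)$, and \eqref{signature} gives $i=t$. By duality, it remains to
check that a submodule of $\cP_{2t}^+$ which has a $K$-type $\lambda$ outside
$\cL_{t,t}$ contains some $\cL_{t,i}$ with $i\ne t$.

By symmetry we may assume that $\lambda_{t+1}>-\kappa$. Then
$\lambda_1,\dots,\lambda_{t+1}$ lie above their barriers. The barrier
$1-\kappa$ for $\lambda_{t+2}$ has the wrong parity. So these entries can be
raised, in order, until $\lambda_{t+2}\ge\kappa+2$. This inequality defines a
submodule, all of whose irreducible submodules have $i\ge t+2$.

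\smallskip\noindent
\textbf{Step 3.}
Suppose that a functional as in the lemma exists. It gives a $G_d$-map from
$\FJ_q(\cE_{a,\infty})\hot\ol{\Pi_\infty}$ to the distribution vectors of
$\sigma_\infty$. By the Dixmier--Malliavin and closed graph theorems, this map
lands continuously in the smooth vectors. Compose it with the
$\psi_B$-functional of $\sigma_\infty$ for $B=1_d$, which is invariant under
$SO(d)$. The result factors through
$\FJ_{q\perp B}(\cE_{a,\infty})\hot\omega_B\hot\ol{\Pi_\infty}$.

By Step 2 the first factor is $\cL_{t,t}$, and $SO(d)$ acts trivially on it by
Lemma \ref{degenerate}(1). We obtain a non-zero invariant functional on
$\cL_{t,t}\otimes\Theta\otimes\ol{\Pi_\infty}$, where $\Theta$ is the theta lift
to $G_{2t}$ of a character of $O(d)$. By \cite{KV78}, $\Theta$ is a lowest
weight module, and its lowest $K$-type $\rho_\Theta$ has entries in
$\{\frac d2,\frac d2+1\}$.

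If $\Pi_\infty$ is a highest weight module, then the spectrum of the centre of
$\mathfrak k$ on $\Theta\otimes\ol{\Pi_\infty}$ is bounded below. On the
irreducible module $\cL_{t,t}$ it is unbounded in both directions, so there is
no invariant pairing.

Let $\Pi_\infty$ be a lowest weight module with lowest $K$-type $\rho_\Pi$. The
entries of $\rho_\Pi$ are non-negative, by unitarity. The tensor product of a
lowest weight module and a highest weight module is generated by the product of
their extreme $K$-types. Hence some $K$-type $\lambda$ of $\cL_{t,t}$ occurs in
$\rho_\Pi\otimes\rho_\Theta^\vee$, and $\lambda_{2t}\ge-\frac d2-1$. But
$\lambda_{2t}\le-\kappa$ and $\kappa>a\ge d+2$. This contradiction proves Lemma
\ref{real}. \qed

\section{Proof of Proposition \ref{start}}

\subsection{The global integral}
Choose a holomorphic vector $\varphi\in\pi$ and a positive definite diagonal
matrix $T$ with $\varphi_T(1)\ne0$. Write the symplectic space of $G_{2n}$ as
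$$\BW=X\oplus W\oplus X',\qquad W=Y\oplus Y',$$
where $X,X'$ and $Y,Y'$ are dual pairs of isotropic subspaces of dimension $n$.
Regard $T$ as a form on $X$ and on $Y$, and let $\eta:Y\to X$ be the isometry
which matches the bases. Put $J=Sp(W)\ltimes U_X$ and $N_J=Y^2+XY$. We realize
$\omega=\omega_{-T}$ on $\cS(\Hom(Y,X))$, and we induce $I_n(s)$ from the
stabilizer $P$ of $Y\oplus X'$.

The group $XY=\Hom(X',Y)$ lies in $GL(Y\oplus X')$. It acts on the functional
$\phi\mapsto\phi(\eta)$ by a non-degenerate character. Let $\Sh_n$ be the
Fourier coefficient of $\Delta_n$ for this character. It is non-zero, and it is
a product of local functionals which are unique up to scalars (\cite{CFGK23}).

For an automorphic form $E$ on $G_{2n}$ put
$$\langle E\rangle=\int_{[J]}E(j)\,\ol{\theta_{-T}^\phi(j)\varphi(j)}\,dj,$$
and let $Z(s,f)=\langle E(f,s)\rangle$ for a section $f$ of $I_n(s)$.

\begin{thm}[Jin--Yan, \cite{JY23}]\label{jy}
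Let $n$ be even, and let $\tau$ be any cuspidal representation of
$PGL_2(\BA)$. Let $S\supset\{2,3\}$ be a finite set of primes outside which all
the data are unramified and $T$ is unimodular. For $\mathrm{Re}(s)\gg0$,
$Z(s,f)$ is the product of
\begin{equation}\label{zeta}
\int_{N_J\bs J}\Sh_n(f_s(j))\,\ol{\varphi_T(j)\,\omega(j)\phi(\eta)}\,dj,
\end{equation}
taken over the places in $S\cup\{\infty\}$, and
$$\Lambda^S(s)=\frac{L^S(s+\frac12,\pi\times\tau\chi_T)}
{L^S(s+\frac{n+1}2,\tau)\prod_{i=1}^{n/2}\zeta^S(2s+2i)\,
L^S(2s+2i-1,\tau,\Sym^2)} .$$
\end{thm}

For $p\in S$, let $\phi_p$ be the characteristic function of a small
neighbourhood of $\eta$. Let $f_p^\circ$ be the section supported on $PK'$, for a
sufficiently small compact open subgroup $K'$, whose value on $K'$ is a fixed
vector not killed by $\Sh_n$. Since $PJ$ is open and $J\cap P=GL(Y)N_J$, the
integrand of \eqref{zeta} at $p$ is then supported near the identity, and it is
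constant there. Consequently
\begin{equation}\label{euler}
Z(s,f_\infty\otimes f^\circ)=c\,Z_\infty(s,f_\infty,\phi_\infty)\,\Lambda^S(s),
\qquad c\ne0 .
\end{equation}
Here $f^\circ=\otimes_p f_p^\circ$ is spherical outside $S$. The factor
$Z_\infty$ is the integral \eqref{zeta} over $\BR$, with $\varphi_T$ replaced by
the holomorphic Fourier kernel $\cW$ of weight $k$ and index $T$.

\subsection{The choice of $\tau$}

\begin{lem}\label{tau}
There are $\tau$ and $S$ as in Theorem \ref{jy} such that $\tau_\infty$ has
weight $2\kappa$, $L(\frac12,\tau)\neq0$, every $\tau_p$ is a principal series
$\chi_p\times\chi_p^{-1}$ with $\chi_p$ unitary, and $\chi_p^2\ne1$ for $p\in S$.
\end{lem}

\begin{proof}
Let $S_0$ consist of $2$, $3$ and the bad primes of $\varphi$ and $T$. Choose a
Dirichlet character $\beta$ such that $\beta$ and $\beta^2$ are ramified exactly
at $S_0$, and the conductor $C$ of $\beta^2$ is large. There is a newform of
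weight $2\kappa$, level $C$ and character $\beta^2$. Let $\tau_0$ be its twist by
$\beta^{-1}$. All the $\tau_{0,p}$ are unitary principal series
$\chi_p\times\chi_p^{-1}$, by Deligne's theorem and the theory of newforms, and
$\chi_p^2$ is ramified for $p\in S_0$.

If $\chi_p^2=1$, then $\sqrt p$ lies in the number field generated by the Hecke
eigenvalues and the values of $\beta$. So the set $S_1$ of such primes is finite.
For a quadratic character $\epsilon$, the root number of $\tau_0\epsilon$ is
$\epsilon_\infty(-1)$ times that of $\tau_0$. Hence it equals $1$ for some
$\epsilon$ unramified at $S_1$. By \cite[Theorem B]{FH95}, we may choose such an
$\epsilon$ with $L(\frac12,\tau_0\epsilon)\ne0$. Take $\tau=\tau_0\epsilon$, and
let $S$ be the union of $S_0$ and the primes ramified in $\epsilon$.
\end{proof}

\subsection{An unfolding}

\begin{lem}\label{unfold}
Let $l\in\{m,r\}$. Suppose that $\langle E\rangle\ne0$ for an Eisenstein series
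$E$ attached to $\Delta_{n-l}|\cdot|^s\rtimes\cE_l$, with $\mathrm{Re}(s)\gg0$.
Then $(l+t,t)$ is effective for some $0\le t\le m$.
\end{lem}

\begin{proof}
The series $E$ is a sum over the rational isotropic subspaces $L$ of dimension
$2(n-l)$, and we unfold it along the $J(\BQ)$-orbits. If $L\cap X\ne0$, then
$(L\cap X)^2\subset U_L$. The character $\psi_{-T}$ is non-trivial on this group
because $T$ is definite, so such an orbit contributes nothing.

Let $L\cap X=0$. Put $X_2=X\cap L^\perp$, and let $X_3$ be its orthogonal
complement for $T$. Using $U_X(\BQ)$, we may assume that $L=X_3'\oplus Y_0$,
where $X_3'\subset X'$ is the annihilator of $X_2$ and $Y_0\subset W$ is
isotropic. Let $W_0=Y_0^\perp/Y_0$, formed in $W$, have dimension $2d$. Then
$L^\perp/L=X_2\oplus W_0\oplus X_2'$. The stabilizer of $L$ in $J$ contains the
group $B$ generated by
$$Sp(W_0),\qquad U_{Y_0}\cap Sp(W),\qquad XY_0,\qquad X_2^2+X_2W_0 .$$
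If the orbit contributes, then the inner integral over $[B]$ is non-zero for some
translate of the integrand.

The section is left invariant under $U_{Y_0}\cap Sp(W)$ and $X_2Y_0$. The group
$X_3Y_0$ acts through $GL(L)$, and $Sp(W_0)\ltimes(X_2^2+X_2W_0)$ acts through
$\cE_l$. Expand the theta series along $XY_0$ as $\sum_y\theta_y$, with
$y\in\Hom(Y_0,X)(\BQ)$. Integration over $X_2Y_0$ forces $y(Y_0)\subset X_3$.
Integration over $Y_0^2$ gives the coefficient of $\varphi$ for the form
$T\circ y$. This form must be positive definite, so $y$ is injective.

Write $T=T_0\perp T_1\perp T_2$, where $T_0$ is the restriction to $y(Y_0)$ and
$T_2$ is the restriction to $X_2$. For a pure tensor $\phi$, the function
$\theta_y$ is a product $\theta_{-T_0}\theta_{-T_1}\theta_{-T_2}$ of theta series
for $W_0$. The group $U_{Y_0}\cap Sp(W)$ acts on the first factor as its
Heisenberg group, and $X_2^2+X_2W_0$ acts in the same way on the third.
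Integrating over these two groups, we find that
\begin{equation}\label{period}
\int_{[G_d]}\xi(g)\,\theta_{T_1}(g)\,\ol{\varphi'(g)}\,dg\ne0
\end{equation}
for some $\xi\in\cD_{-T_2}\cE_l$ and $\varphi'\in\cD_{T_0}\pi$.

We have $\dim T_0=n-d$ and $\dim T_2=2l-d$. So $\dim T_1=2t$ with $t=d-l$, and
$0\le t\le\min(l,n-l)=m$. Put $a=l+2t$ and $q=-(T_1\perp T_2)$. Then
$a\le n+m<\kappa$, and $q$ has signature $(0,d)=(a-d-t,a-t)$. Since
$T_1\perp-T_1\cong H^{2t}$, (E3) gives
$$\cD_{T_1}\cD_q\cE_a=\cD_{-T_2}\cE_l .$$
By \eqref{svn}, the integral \eqref{period} is a limit of $T_1$-th Fourier
coefficients of lifts \eqref{lift}. So some lift is non-zero.
\end{proof}

\subsection{An Eisenstein series in two variables}
Suppose that Proposition \ref{start} fails for the $\tau$ of Lemma \ref{tau}.
Then $\langle E\rangle=0$ for all the series in Lemma \ref{unfold}. Let $f$ be a
standard $K$-finite section of
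$$\Delta_r|\cdot|^{s_1}\times\Delta_m|\cdot|^{s_2}\rtimes1,$$
and put $\cZ(s_1,s_2)=\langle E(f,s_1,s_2)\rangle$. The singularities of
Eisenstein series lie on root hyperplanes (\cite[IV.1]{MW95}). Four such lines
pass through the point $(\frac r2,\frac m2)$. The order of the pole along a line
may be computed at generic points of any open part of it.

\smallskip
(a) \emph{The line $s_2=\frac m2$.} For $\mathrm{Re}(s_1)\gg0$, the pole of the
Eisenstein series is simple, and the residue is attached to
$\Delta_r|\cdot|^{s_1}\rtimes\cE_m$. So $\cZ$ has no pole along this line.

(b) \emph{The line $s_1=\frac r2$.} Use the functional equation which interchanges
the two factors, and argue as in (a) with $\Delta_m|\cdot|^{s_2}\rtimes\cE_r$.
Again $\cZ$ has no pole.

(c) \emph{The line $s_1-s_2=\frac n2-m$.} By \cite[Theorem 1.1]{GS24b}, the poles
with $\mathrm{Re}(s_1-s_2)\ge0$ of the Eisenstein series on $GL_{2n}$ attached to
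$\Delta_r|\cdot|^{s_1}\times\Delta_m|\cdot|^{s_2}$ are simple, and lie at
$s_1-s_2=\frac n2-i$ with $0\le i<m$. Taking $\mathrm{Re}(s_1+s_2)\gg0$, we see
that this line is not polar.

(d) \emph{The line $s_1+s_2=\frac n2$.} Write its points as
$(s+\frac m2,\frac r2-s)$. We have
$E(f,s_1,s_2)=E(M_m(s_2)f,s_1,-s_2)$. By the theorem quoted in (c), with $i=0$,
the pole is at most simple. The residue of $\cZ$ is
$Z(s,\rho M_m(\frac r2-s)f)$, where $\rho$ is induced by the quotient map
$\Delta_r|\cdot|^{m/2}\times\Delta_m|\cdot|^{-r/2}\to\Delta_n$.

\smallskip
It follows that $(s_1+s_2-\frac n2)\cZ$ is holomorphic near $(\frac r2,\frac m2)$.
So the residue in (d) is holomorphic at
$$s_0=\frac{r-m}2 ,$$
although $M_m(\frac r2-s)$ has a pole there. With
$A(s)=(s-s_0)\rho M_m(\frac r2-s)$, this says that
\begin{equation}\label{vanish}
Z(s,A(s)f)\ \text{ vanishes at } s=s_0 .
\end{equation}
By linearity, \eqref{vanish} holds for every $K$-finite section $f$ which is
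holomorphic near $s_0$.

The local operators $M_{m,v}$ converge near $\frac m2$, since $\tau_v$ is tempered
and all the exponents are positive. By (E2), $A(s)=c(s)\otimes_vA_v(s)$, where
$c(s)$ is holomorphic and non-zero at $s_0$. Here the $A_v(s)$ are holomorphic
near $s_0$, and they preserve the normalized spherical vectors outside $S$.

\begin{lem}\label{local}
(1) For $p\in S$, the map $A_p(s_0)$ is onto $I_{n,p}(s_0)$.

(2) The integral $Z_\infty$ converges absolutely for $\mathrm{Re}(s)>0$, where it
is holomorphic in $s$ and continuous in the data. It does not vanish identically on
the image of $A_\infty(s_0)$.
\end{lem}

By (1), for $p\in S$ there is a section $f_p$, holomorphic near $s_0$, with
$A_p(s)f_p=f_p^\circ$. Indeed, on $K'$-fixed vectors $A_p(s)$ is a holomorphic
family of maps between finite-dimensional spaces, and it is surjective at $s_0$.
By (2), we can choose $\phi_\infty$ and a $K$-finite $f_\infty$ with
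$Z_\infty(s_0,A_\infty(s_0)f_\infty,\phi_\infty)\ne0$. Finally,
$$s_0+\frac12=\frac{n+1}2-m>1+\nu .$$
So all the Euler products in $\Lambda^S(s_0)$ converge absolutely, and
$\Lambda^S(s_0)\ne0$. Now \eqref{euler} contradicts \eqref{vanish}. Proposition
\ref{start} is thus reduced to Lemma \ref{local}. \qed

\section{Proof of Lemma \ref{local}}

\subsection{The Langlands quotient}
The representation
$\Delta_{r,v}|\cdot|^{r/2}\times\Delta_{m,v}|\cdot|^{m/2}$ is irreducible, since
the segments $[\frac12,r-\frac12]$ and $[\frac12,m-\frac12]$ are not linked
(\cite[I.9]{MW89}). Its exponents are positive. Hence the source of $A_v(s_0)$ is a
quotient of a standard module. Let $Q_v$ be the Langlands quotient. It occurs at
most once in $I_{n,v}(s_0)$, whose composition factors are among those of the same
standard module.

The constant term embeds $\Delta_n$ in
$\Delta_m|\cdot|^{-r/2}\times\Delta_r|\cdot|^{m/2}$. This gives a map
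$$\iota_v:\ I_{n,v}(s_0)\hookrightarrow
\Delta_{m,v}|\cdot|^{-\frac m2}\rtimes I_{r,v}(\tfrac r2)\longrightarrow
\Delta_{m,v}|\cdot|^{-\frac m2}\rtimes\cE_{r,v}.$$
It is non-zero, because the values at the identity of the sections in
$I_{n,v}(s_0)$ fill up $\Delta_{m,v}\otimes I_{r,v}(\frac r2)$. The target embeds in
the opposite standard module, so $Q_v$ is its only irreducible submodule.

\begin{lem}\label{image}
The image of $\iota_v$ is $Q_v$, and $\iota_v\circ A_v(s_0)\ne0$.
\end{lem}

\begin{proof}
Consider the constant term along $GL_2^n$ of the Eisenstein series attached to
$I_n(s)$. At $s_0$ its exponents are obtained from
$(\frac12-m,\dots,r-\frac12)$ as follows: negate and reverse the last $j$ entries,
and shuffle them with the others. The exponent
$$(\tfrac12-m,\dots,-\tfrac12,\ \tfrac12-r,\dots,-\tfrac12)$$
arises only once. Indeed, the signs force $j=r$, and the position of the entry
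$\frac12-r$ determines the shuffle, because $r>m$. The corresponding term is given
by $M_r(s+\frac m2)$. By (E2), its residue at $s_0$ is $\otimes_v\iota_v$.

Thus $\otimes_v\iota_v$ factors through the residue of the Eisenstein series, which
is semisimple by (E1). So the image of $\iota_v$ is semisimple, and it equals $Q_v$.

The image of $M_{m,v}(\frac m2)$ is non-zero, so evaluation at the identity maps it
onto $\Delta_{m,v}|\cdot|^{-m/2}$. The sections induced from it therefore restrict
onto $\Delta_{r,v}|\cdot|^{r/2}\times\Delta_{m,v}|\cdot|^{-m/2}$, and
$A_v(s_0)\ne0$. Hence $Q_v$ is a composition factor of the image of $A_v(s_0)$. By
multiplicity one, it is not a composition factor of $\ker\iota_v$.
\end{proof}

\subsection{Proof of Part (1)}
By Lemma \ref{image}, it suffices to show that $I_{n,p}(s_0)$ has a unique maximal
submodule. Write $\chi=\chi_p$. For a representation of a symplectic group, let
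$r_\chi$ be the summand of its Siegel Jacquet module with cuspidal support in
$\chi|\cdot|^{\frac12+\BZ}$. This is an exact functor.

Let $\Pi$ be a representation of finite length of a general linear group, with
cuspidal support in the same set. As $\chi$ is unitary and $\chi^2\ne1$, the
geometric lemma gives $r_\chi(\Pi\rtimes1)=\Pi$. Moreover $r_\chi$ kills no
non-zero subquotient of $\Pi\rtimes1$. This follows from the isomorphisms
$$\chi^{-1}|\cdot|^x\times\chi|\cdot|^y\cong\chi|\cdot|^y\times\chi^{-1}|\cdot|^x,
\qquad\chi^{-1}|\cdot|^x\rtimes1\cong\chi|\cdot|^{-x}\rtimes1 .$$
So $\Pi$ and $\Pi\rtimes1$ have the same lattice of submodules.

In particular
$\chi^{-1}|\det_n|^{s_0}\rtimes1\cong\chi|\det_n|^{-s_0}\rtimes1$, since the second
is irreducible and the two have the same composition factors. Therefore
$$I_{n,p}(s_0)\cong\big(\chi|{\det}_n|^{s_0}\times\chi|{\det}_n|^{-s_0}\big)\rtimes1 .$$
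The representation in brackets is induced from two linked segments. It is
indecomposable of length two (\cite[Proposition 4.6]{Z80}), so it has a unique
maximal submodule. \qed

\subsection{Proof of Part (2)}
We work over $\BR$ and drop the index $\infty$ from representations. In Step 2 we
also use the integral in degree $r$ and weight $k-\frac m2=\kappa+\frac r2$, which we
denote by $Z_\infty^{(r)}$.

\smallskip\noindent
\textbf{Step 1: convergence and non-vanishing.}
Write $j=gzxk'$ with $g\in GL(Y)$, $z\in X^2$, $x\in XY'$ and $k'\in U(n)$. Let $s$ be
real. Taking the Haar measure into account, the absolute value of the integrand in
\eqref{zeta} is
$$|\det g|^{k+s-\frac{n+1}2}e^{-2\pi\,\tr({}^tgTg)}\,
|\omega(k')\phi(\eta g+x)|\,\big|\Sh_n\big(\diag(g,1)f_s(zxk')\big)\big| ,$$
where $\diag(g,1)$ acts by the unitary representation $\Delta_n$. By \cite{SS90} and
uniqueness, the map $\xi\mapsto\Sh_n(\diag(g,1)\xi)$ is, up to a constant, an isometry
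from $\Delta_n$ to $L^2(GL_n(\BR))$. The Iwasawa decomposition gives
$$\|f_s(zxk')\|\ll\det(1+z^2)^{-\frac12(s+n+\frac12)}(1+|x|)^{C},$$
which is integrable in $z$ for $s>-\frac12$. Apply the Cauchy--Schwarz inequality in
$g$. We get absolute convergence, with continuous bounds, when $s>-\frac12$ and
$k+s>n$. The same criterion covers $Z_\infty^{(r)}$ at $s=\frac r2$.

Let the support of $f$ shrink to $P$. After normalization, the integral tends to an
integral over $GL(Y)$ in which $\phi(\eta g)$ is an arbitrary test function. So
$Z_\infty(s_0,\cdot,\cdot)\neq0$.

\smallskip\noindent
\textbf{Step 2: $Z^{(r)}_\infty(\frac r2,\cdot,\cdot)$ vanishes on
$\cK=\ker(I_r(\frac r2)\to\cE_r)$.}
This is a local statement which depends only on $\kappa$ and $r$. We prove it with an
auxiliary global representation. Since $\kappa\ge15$, there is an eigenform of level one
and weight $2\kappa$. Choose $r'\in\{r,r+2\}$ with $r'/2\equiv\kappa\pmod2$, and take its
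Ikeda lift of degree $r'$ and weight $\kappa+\frac{r'}2$ (\cite{I01}). If $r'=r+2$, pass
to a summand of a non-zero descent by a binary form and use Lemma \ref{degenerate}(1). In
both cases we get an irreducible $\sigma$, holomorphic of degree $r$ and weight
$\kappa+\frac r2$, with
$$L^S(s,\sigma)=\zeta^S(s)\prod_{i=1}^rL^S(s+\tfrac{r+1}2-i,\tau_1).$$
Here $\tau_1$ is a cuspidal representation of $PGL_2(\BA)$ of weight $2\kappa$.

Apply \eqref{euler} to $\sigma$, with a suitable index $T'$ and with
$\tau_1\chi_{T'}$ in place of $\tau$. The factor $\Lambda^S(s)$ has a pole at
$s=\frac r2$, coming from $i=r$. By (E1), the residue of the Eisenstein series at
$\frac r2$ is semisimple, so it vanishes when $f_\infty\in\cK$. For such $f_\infty$ the
left side of \eqref{euler} is holomorphic at $\frac r2$. Hence the local integral
vanishes there.

\smallskip\noindent
\textbf{Step 3: $Z_\infty(s_0,\cdot,\cdot)$ vanishes on $\ker\iota$.}
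Split the bases into the first $m$ and the last $r$ vectors, and write
$X=X_m\oplus X_r$, $T=T_m\perp T_r$, $\BW=\BW_m\oplus\BW_r$, and so on. Let
$J_r=Sp(W_r)\ltimes U_r$ be the Jacobi group of $\BW_r$. Embed $\Delta_n$ in the
representation induced from the stabilizer of $Y_m\oplus X_m'$. Then, up to a constant,
$$\Sh_n(\xi)=\int_{X_mY_r}(\Sh_m\otimes\Sh_r)(\xi(u))\,du .$$
Indeed, the right side converges and is non-zero, by exchanging the roots in $X_mY_r$ and
$Y_mY_r'$ (\cite[Section 7.1]{GRS11}), and it has the equivariance which characterizes
$\Sh_n$.

Let $f\in\ker\iota$. View it as a section of
$\Delta_m|\cdot|^{-m/2}\rtimes I_r(\frac r2)$, and put
$\cF(j)=(\Sh_m\otimes1)f(j)$. Then $\cF$ takes values in $\cK$. We have
$$Z_\infty(s_0,f,\phi)=\int_{Y^2\bs Sp(W)}\cJ(h)\ol{\cW(h)}\,dh,$$
where
$$\cJ(h)=\int_{(XY_m+X_rY_r)\bs U_X}\Sh_r\big(\cF(uh)(1)\big)\,
\ol{\omega(uh)\phi(\eta)}\,du .$$
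By Step 1 and Fubini's theorem, it is enough to prove, for $h\in GL(Y_m)U(n)$, that
\begin{equation}\label{inner}
\int_{Y_r^2\bs Sp(W_r)}\int_{Y_mY_r'}\cJ(ygh)\ol{\cW(ygh)}\,dy\,dg=0 .
\end{equation}

In $\cJ$ write $u=u_ru_1u_2$, with $u_r\in X_rY_r\bs U_r$, $u_1\in X_mX+X_mW_r$ and
$u_2\in XY_m'$. The last two groups are normalized by $Sp(W_r)$. For a Schwartz function
on $\Hom(Y,X)$, let a superscript $\flat$ denote its restriction to the maps which agree
with $\eta$ on $Y_m$. Put
$$\cA=\iint\cF(u_1u_2h)\otimes\ol{(\omega(u_1u_2h)\phi)^\flat}\,du_1du_2 .$$
We claim that this integral converges in the Fr\'echet space
$$\cK\hot\cS(\Hom(Y_r,X_r))\hot\cS(\Hom(Y_r,X_m)).$$
All the factors have moderate growth, and the restriction of $\phi$ gives rapid decay in
$u_2$. For $u_1$, note that $\cF$ is left invariant under $Y_m(X_m'\oplus\BW_r)$ and
transforms under $Y_mX_m$ by a non-degenerate character. Let $y_0\in Y_m$ and
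$v\in X_m'\oplus\BW_r$. The right derivative along $y_0v$ then multiplies $\cF(u_1)$ by
the pairing of $y_0$ with the $X_m$-component of $u_1v$. These components form a system
of polynomial coordinates for $u_1$. Uniform moderate growth therefore gives rapid decay
in $u_1$, with polynomial dependence on $u_2$, and the claim follows.

The function $\cF$ is left invariant under $y$, and $\omega(y)$ moves the point $\eta$ in
the direction of $\Hom(Y_r,X_m)$. Identify $y$ with this coordinate. Then $\cJ(ygh)$ is
the value at $\cA$ of the linear form
$$f_1\otimes\ol{\phi_1}\otimes\ol{\phi_2}\ \longmapsto\
\cJ_r(f_1,\phi_1)(g)\cdot\ol{\omega_{-T_m}(g)\phi_2(y)},$$
where $\cJ_r$ is the analogue of $\cJ$ in degree $r$. On the other hand, the explicit
formula for $\cW$ gives
$$\cW(ygh)=c(h)\,\cW_r(g)\cdot\omega_{T_m}(g)\phi_0(y).$$
Here $\phi_0$ is the Gaussian, and $\cW_r$ is the Fourier kernel of weight $k-\frac m2$
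and index $T_r$. Integration in $y$ is the invariant pairing between $\omega_{T_m}$ and
$\omega_{-T_m}$, so its result does not depend on $g$. Hence the left side of
\eqref{inner} is the value at $\cA$ of the continuous linear form
$$f_1\otimes\ol{\phi_1}\otimes\ol{\phi_2}\ \longmapsto\
\ol{c(h)}\,Z_\infty^{(r)}(\tfrac r2,f_1,\phi_1)\int\ol{\phi_0(y)\phi_2(y)}\,dy .$$
This form vanishes for $f_1\in\cK$ by Step 2, which proves \eqref{inner}.

\smallskip
By Steps 1 and 3, for a suitable $\phi$ the functional $Z_\infty(s_0,\cdot,\phi)$ is
non-zero and factors through the image of $\iota$. By Lemma \ref{image}, that image is
irreducible, and the image of $A_\infty(s_0)$ maps onto it. Part (2) follows, and with it
Theorems \ref{main3}, \ref{main1} and \ref{main2}. \qed

\end{document}
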